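\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\null\hfill\rule{5pt}{5pt}\par\medskip}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ck}{{\cal K}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{\sffamily Inelastic scattering of nonlinear Schr\"odinger solitons\\
on reflecting and transmitting impurities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an impurity which both reflects and transmits cannot scatter a
soliton of the focusing nonlinear Schr\"odinger equation elastically. After the
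collision, every interval of velocities carries a positive amount of mass. The
impurity may have any strength, an arbitrary shape, internal degrees of freedom
and its own nonlinearity. The condition is that its linear reflection and
transmission amplitudes do not vanish at the complex wave number of the
soliton, and a $\delta$-impurity satisfies it for every soliton. For the
$\delta$-impurity we also treat any number of incoming solitons, and show that
a collision without radiation is necessarily even or odd. Both results rest on
a rigidity theorem on the half-line which requires no boundary condition.
\end{abstract}

\section{Introduction}

A basic question about impurities in $1+1$ dimensions is whether reflection,
transmission and an integrable bulk interaction can coexist. Assuming
factorized scattering, Delfino, Mussardo and Simonetti \cite{DMS} found that
they cannot (see also \cite{CFG}). Reflection--transmission algebras \cite{MRS}
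avoid this conclusion by giving up Galilean invariance of the bulk scattering
matrix. Caudrelier, Mintchev and Ragoucy \cite{CMR} proposed the nonlinear
Schr\"odinger (NLS) equation with a $\delta$-impurity, classical and quantum,
as an example. The solvable many-body model of \cite{CC} contains, however, an
additional interaction between mirror points, and without it the spectra
computed in \cite{Ols} show signs of chaos. Elastic collisions of NLS solitons
are known for purely transmitting defects \cite{CZ} and for integrable
boundaries \cite{BH}. The latter also describe the even and odd solutions in
the presence of a $\delta$-impurity \cite{DP}.

That a soliton radiates when it hits any other impurity is the common outcome
of perturbation theory and numerical experiments \cite{KM,GHW}. The rigorous
descriptions of such collisions use a small parameter. They concern fast
solitons \cite{HMZ,DH} or weak impurities \cite{HZ} over a finite time, or
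slowly varying media \cite{Mun}. The inelasticity theorem of Martel and Merle
\cite{MM11} for soliton--soliton collisions is perturbative as well. The
difficulty is that the radiation can be extremely weak, while the solution
during the collision is not known even approximately.

In this paper we prove inelasticity with no small parameter and no ansatz for
the scattering. Theorem \ref{A} states that a soliton with spectral parameter
$k$ emits mass at all velocities, on both sides of the impurity, as soon as
$R(k)T(k)\ne0$. In particular, an impurity which scatters all solitons
elastically is purely reflecting or purely transmitting. This is a classical
form of the no-go statement of \cite{DMS}, derived from the equation of motion.
Theorem \ref{B} states that, for a $\delta$-impurity, the even and odd sectors
contain all the multi-soliton collisions without radiation. We know of no
earlier non-perturbative result of either kind for the NLS model with an
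impurity.

The mechanism is simple. Long before the collision, the exponentially small
tail of the soliton is scattered linearly and produces an outgoing tail on each
side. We show that a half-line without radiation carries an exact
multi-soliton. Each outgoing tail must then grow into a complete soliton, as
massive as the incoming one, and there is not enough mass for two.

Our tools have the following origins. We use both equations of the
Zakharov--Shabat Lax pair \cite{ZS} simultaneously, as in the method of Fokas
\cite{FIS}, but we assume nothing about the boundary values as $t\to+\infty$.
The idea of classifying non-radiating solutions in an exterior region comes
from the work of Duyckaerts, Kenig and Merle \cite{DKM} on the wave equation.
The proof of theorem \ref{B} is a rigorous version of the Painlev\'e test
\cite{WTC}.

Section \ref{s2} defines the model and states the results. The half-line is
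studied in section \ref{s3}, and the two theorems are proved in section
\ref{s4}. Section \ref{s5} discusses extensions and limitations. One lemma on
complex singularities is proved in the appendix.

\section{Solitons and impurities in the NLS model\label{s2}}

\subsection{The model}

We consider the NLS equation with the sign of the coupling which admits
solitons,
\begin{equation}\label{nls}
iu_t+u_{xx}+2|u|^2u=0\,.
\end{equation}
For a $\delta$-impurity of strength $\eta\in\RR\setminus\{0\}$, the functions
$u_\pm(t,x)=u(t,\pm x)$ solve (\ref{nls}) for $x>0$ and are coupled by
\begin{equation}\label{delta}
u_+=u_-\,,\qquad \partial_xu_++\partial_xu_-=2\eta\,u_+\qquad\text{at }x=0\,.
\end{equation}
A general impurity is conveniently described as a black box \cite{SZ} attached
to two half-lines.

\begin{defi}\label{imp}
An impurity is a self-adjoint operator $H$ on
$\ck\oplus L^2(\RR_+)\oplus L^2(\RR_+)$, where $\ck$ is a Hilbert space, with
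the following two properties.
\begin{itemize}
\item If $f=(f_0,f_+,f_-)\in D(H)$, then $(Hf)_\pm=-f_\pm''$ for $x>0$.
\item If $f_0=0$ and $f_\pm\in H^2$ vanish near $0$, then $f\in D(H)$ and
$(Hf)_0=0$.
\end{itemize}
A solution is a continuous curve $u=(u_0,u_+,u_-)$, $t\in\RR$, with $u_\pm$
bounded and continuous in $H^1(\RR_+)$, which satisfies weakly
\begin{equation}\label{bb}
iu_t=Hu+N\,,\qquad N=\big(N_0,\,-2|u_+|^2u_+,\,-2|u_-|^2u_-\big)\,.
\end{equation}
Here $N_0(t)\in\ck$ is continuous, $\im\langle u_0,N_0\rangle=0$, and
$\|N_0\|\le C\|u_0\|^{1+\mu}$ for some $\mu>0$.
\end{defi}
The mass $\|u(t)\|^2$ is conserved. Taking $\ck=0$ gives (\ref{delta}) and all
the point defects listed in \cite[section 5]{CMR}. Taking $\ck=L^2(-L,L)$ gives
the NLS equation on the line with a real integrable potential supported in
$[-L,L]$. In these examples every finite energy solution is global and bounded
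in $H^1$, by conservation of mass and energy.

Let $D_1,\dots,D_4$ be the open quadrants of the $k$-plane, numbered
counterclockwise. For $k\in D_1$, a solution of $Hf=4k^2f$ on which no
condition is imposed at infinity has the form
\begin{equation}\label{stat}
f_\pm=\alpha_\pm e^{-2ikx}+\beta_\pm e^{2ikx}\,.
\end{equation}
Since $4k^2$ is not real, there is exactly one such solution for each
$\alpha\in\CC^2$: cut off the growing exponentials near $x=0$ and correct the
error with $(H-4k^2)^{-1}$. Hence $\beta={\bf S}(k)\alpha$, with ${\bf S}$
holomorphic in $D_1$. The reflection and transmission amplitudes are
$R={\bf S}_{++}$ and $T={\bf S}_{-+}$. For (\ref{delta}) they are
\begin{equation}\label{RT}
R(k)=\frac{-i\eta}{2k+i\eta}\,,\qquad T(k)=\frac{2k}{2k+i\eta}\,.
\end{equation}

\subsection{Main results}

The soliton with parameter $k_j=\xi_j+iy_j$, $y_j>0$, has mass $4y_j$ and
velocity $-4\xi_j$. On the half-line $x>0$ it moves towards the impurity when
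$k_j\in D_1$.

\begin{defi}\label{inc}
A solution consists of incoming solitons if, as $t\to-\infty$, one has
$u_0(t)\to0$ and each $u_\pm(t)$ differs by $o(1)$ in $L^2(\RR_+)$ from a
finite, possibly empty, sum
\[
\sum_j\frac{2y_j\,e^{-2i\xi_jx+i\phi_j(t)}}{\cosh 2y_j(x-x_j(t))}\,.
\]
On each side the $\xi_j$ are positive and distinct, and $x_j(t)/t\to-4\xi_j$.
The real phases $\phi_j(t)$ are arbitrary.
\end{defi}
No rate of convergence is required. The usual way to construct such solutions
is the compactness method of \cite{MM06}. Our results apply to all of them,
however they are obtained.

\begin{defi}\label{rad}
A function $u$ on $\RR\times\RR_+$ radiates if
\[
\liminf_{t\to+\infty}\int_{v_1t}^{v_2t}|u(t,x)|^2dx>0
\qquad\text{for all }0<v_1<v_2\,.
\]
\end{defi}
This is a strong property, since one empty window along one sequence of times
violates it. A function which radiates cannot be asymptotic in $L^2$ to
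finitely many solitons or breathers together with a trapped part confined to
$x=o(t)$.

\begin{theo}\label{A}
Let $H$ be any impurity. Let $u$ consist of one incoming soliton, on the side
$+$, with parameter $k_1\in D_1$. If $R(k_1)T(k_1)\ne0$, then both $u_+$ and
$u_-$ radiate.
\end{theo}
By (\ref{RT}), every soliton radiates on every $\delta$-impurity. In general,
unless $R\equiv0$ or $T\equiv0$, the parameters not covered by the theorem form
a discrete subset of $D_1$. This applies to every nonzero compactly supported
potential: $T$ has no zeros, and $R\equiv0$ would make the potential real
analytic \cite{DT}.

With several incoming solitons, elastic collisions do exist. The mirror image
solutions of the Robin and Dirichlet problems \cite{BH} extend to even and odd
solutions of (\ref{delta}). The next theorem excludes all collisions outside
these two sectors.

\begin{theo}\label{B}
Let $u$ solve (\ref{nls})--(\ref{delta}) with $\eta\ne0$ and consist of any
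number of incoming solitons. If neither $u_+$ nor $u_-$ radiates, then
$u_+\equiv u_-$ or $u_+\equiv-u_-$.
\end{theo}

\section{Rigidity on the half-line\label{s3}}

In this section $u$ is a scalar function, bounded and continuous from $\RR$ to
$H^1(\RR_+)$, which solves (\ref{nls}) for $x>0$. No boundary condition is
imposed. We write $P=(t,x)$, $O=(0,0)$, $k=\xi+iy$ and
$\theta=\theta(P,k)=kx+2k^2t$. Constants may depend on $u$.

\begin{theo}\label{H}
Suppose that $u$ does not radiate and that, for some $c>0$,
\begin{equation}\label{past}
\|u(t)\|_{L^2(0,1)}\le Ce^{ct}\,,\qquad t\le0\,.
\end{equation}
Then $u$ is the restriction of an exact multi-soliton. More precisely, there
are a finite square matrix $\Lambda$ with spectrum in $\{y>0\}$ and two row
vectors $c_1,c_2$ such that
\begin{equation}\label{multi}
u=2\,(\Gamma S^{-1}\Gamma^\dagger)_{12}\,,\qquad
|u|^2=\partial_x^2\log\det S\,,
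\end{equation}
where
\begin{equation}\label{GS}
\Gamma=\begin{pmatrix}c_1e^{-i\theta(P,\Lambda)}\\
c_2e^{i\theta(P,\Lambda)}\end{pmatrix},\qquad
S\Lambda-\Lambda^\dagger S=i\,\Gamma^\dagger\Gamma\,,\qquad S>0\,.
\end{equation}
Moreover $u$ and $u_x$ are bounded.
\end{theo}

\subsection{The Lax pair}

Equation (\ref{nls}) is the compatibility condition of $\Psi_x=U\Psi$ and
$\Psi_t=V\Psi$, where
\[
U=-ik\sigma_3+Q\,,\quad
V=(-2ik^2+i|u|^2)\sigma_3+2kQ+i\sigma_3Q_x\,,\quad
Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix}.
\]

\begin{lem}\label{transfer}
There is a transfer matrix $M(P',P;k)$, continuous in the two points and entire
in $k$, which solves in $P'$ the $x$-equation for all $t$ and the $t$-equation
for almost all $x$. It satisfies $\det M=1$ and
$M(\bar k)^\dagger=M(k)^{-1}$. For bounded $|P-P'|$ one has
$\|M\|\le e^{C(1+|k|^2)}$. If $P,P'$ lie in a unit square $I\times I'$ and
$\eps=\sup_{t\in I}\|u(t)\|_{L^2(I')}$, then
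\begin{equation}\label{cell}
\big\|M(P',P;k)-e^{-i(\theta(P')-\theta(P))\sigma_3}\big\|
\le\eps\,e^{C(1+|k|^2)}\,.
\end{equation}
\end{lem}
\prf Let $X(t;x',x)$ be the transfer matrix of the $x$-equation. A
mollification of $u$ solves (\ref{nls}) up to an error which tends to zero
locally uniformly. Passing to the limit gives $X_t=V(x')X-XV(x)$ for almost all
$x,x'$. Combining $X$ with the solution of the $t$-equation at one such $x$
defines $M$. Its algebraic properties are those of $U$ and $V$. To bound it,
use a vertical segment on which $\int|u_x|^2dt\le C$; one exists in every unit
interval of $x$.

For (\ref{cell}), put $Y=e^{i(\theta-\theta(P))\sigma_3}M(\cdot,P)$. By the
$x$-equation, the variation of $Y$ in $x$ is bounded by the right-hand side of
(\ref{cell}). Now average the equation for $Y_t$ against a bump function on
$I'$ and integrate the term containing $Q_x$ by parts. Every remaining term has
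a factor $u$ or $\bar u$ and no derivative of $u$, so the variation of the
average in $t$ obeys the same bound.\finprf

For $y>0$, the Jost solution $\psi=e^{i\theta}(b,a)^T$ is defined by
\begin{equation}\label{jost}
b(x)=-\int_x^\infty e^{2ik(x'-x)}\,ua\,dx'\,,\qquad
a(x)=1+\int_x^\infty\bar u\,b\,dx'\,.
\end{equation}
Let $n(P)=\int_x^\infty|u(t)|^2$. Eliminating $b$ gives a Volterra equation
whose kernel is dominated by a function with integral at most $n/2y$. Hence $a$
and $b$ are holomorphic in $k$ and Lipschitz in $u$ on bounded sets of $L^2$,
and
\begin{equation}\label{volt}
|a-1|\le e^{n/2y}-1\,.
\end{equation}
The vector $\psi$ also solves the $t$-equation, because by (\ref{cell})
transport in time preserves its asymptotics as $x\to\infty$.

\begin{lem}\label{jl}
One has $|a|^2+|b|^2\le1$, and the following hold uniformly in $P$.
\begin{itemize}
\item[(i)] The zeros $k_j$ of $a(P,\cdot)$ satisfy $4\sum\im k_j\le n(P)$.
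\item[(ii)] If $P=(t,x)$ and $P'=(t,x')$ with $x<x'$, then
$\int_\RR|M_{21}(P,P';k)|^2dk\le\pi\int_x^{x'}|u|^2$.
\item[(iii)] For each $d>0$, $(b,a)\to(0,1)$ as $|k|\to\infty$ with $y>0$ and
$|\im k^2|\ge d$.
\item[(iv)] For $k$ in a bounded set, the mean of $g_P^3$, where
$g_P=-\log|a(P,\cdot)|$, over the disc of centre $k$ and radius $y/2$ is at
most $Cy^{-3}$.
\end{itemize}
\end{lem}
\prf The first claim follows from $\partial_x(|a|^2+|b|^2)=4y|b|^2$. Thus $g_P$
is nonnegative and superharmonic, and (\ref{volt}) gives
$\limsup_{Y\to\infty}Yg_P(iY)\le n/2$. Comparing $a$ with its Blaschke factors
gives (i). For the potential truncated to $[x,x']$, the Poisson inequality gives
$\int_\RR g_P\le\frac\pi2\int_x^{x'}|u|^2$. On the real axis
$|M_{21}|^2=|b|^2=1-|a|^2\le2g_P$, which proves (ii).

In (iii) we have $|k|y\ge d/2$. Since $(ua)_x=u_xa-|u|^2b$ is bounded in $L^2$,
an integration by parts in (\ref{jost}) gives $\|b\|_{L^2}\le C$. Insert
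$b=(ua-b_x)/2ik$ in the equation for $a$ and integrate by parts again. This
gives $|a-1|\le C/|k|$, and then $|b|^2\le1-|a|^2\to0$.

For (iv), fix a large $Y$ with $g_P(iY)\le1$. The Green function of the upper
half-plane with pole $k$ is at most $\log5$ on the boundary of the disc and at
least $y/C$ at $iY$. By the minimum principle, the infimum of $g_P$ on the disc
is at most $C/y$. The claim follows from the weak Harnack inequality, which in
the plane holds for every finite exponent.\finprf

\subsection{The solution normalized in the past}

Assume now (\ref{past}). Put $d=c/32$ and let $\Sigma=\{|\im k^2|<2d\}$, which
is a neighbourhood of both axes. Define
\[
\Phi(P,k)=\lim_{j\to\infty}M\big(P,(-j,0);k\big)\,e^{2ijk^2\sigma_3}\,,\qquad
\chi=\Phi\,e^{i\theta\sigma_3}\,.
\]
We denote columns by superscripts. By (\ref{cell}), the step from time $-j-1$
to time $-j$ multiplies $\chi^{(1)}$ by
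${\rm diag}(1,e^{4ik^2})+O(e^{C(1+|k|^2)-cj})$. When $\im k^2>-2d$ we have
$|e^{4ik^2}|\le e^{c/4}$. The discrete Gronwall inequality then shows that the
first column converges and is holomorphic for $\im k^2>-2d$. The same holds for
the second column when $\im k^2<2d$. Locally uniformly in these domains,
\begin{equation}\label{chias}
\chi^{(l)}(t,x,k)=e_l+O(e^{ct})\,,\qquad t\to-\infty,\quad 0\le x\le1\,.
\end{equation}
At each fixed $P$ the same inequality gives
\begin{equation}\label{order}
\|\chi(P,k)\|\le e^{C(1+|k|^4)}\,,\qquad k\in\Sigma\,,
\end{equation}
because $\prod_j(1+Le^{-3cj/4})\le e^{C\log^2L}$ for $L\ge2$. On $\Sigma$ we
have
\begin{equation}\label{sym}
\det\chi=1\,,\qquad\chi_{11}(k)=\overline{\chi_{22}(\bar k)}\,,\qquad
\chi_{21}(k)=-\overline{\chi_{12}(\bar k)}\,,
\end{equation}
so $\chi$ is unitary for real $k$.

For $k\in D_2$ the constant Wronskian $\det(\psi,\Phi^{(2)})$ is
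$O(|e^{2i\theta}|)$, which tends to zero as $t\to-\infty$. Hence
$\psi=A\Phi^{(2)}$, that is,
\begin{equation}\label{Adef}
\chi^{(2)}=\frac1A\begin{pmatrix}b\\a\end{pmatrix},\qquad
A(k)=\lim_{t\to-\infty}a(t,0,k)\,.
\end{equation}
By Vitali's theorem the limit exists for all $y>0$. The function $A$ satisfies
$|A|\le1$ and the bounds (iii), (iv) of lemma \ref{jl}. Thus (\ref{Adef})
continues $\chi^{(2)}$ meromorphically to the upper half-plane. In view of
(\ref{sym}), the only piece of $\chi$ still missing is $\chi^{(1)}$ in $D_2$.
The absence of radiation will provide it.

Introduce
\[
r(P)=\frac{\Phi_{21}}{\Phi_{22}}\,,\qquad f(P)=\chi_{21}e^{-2i\theta}\,,\qquad
E(P)=M_{21}(P,O)\,e^{-i\theta(P)}\,.
\]
The function $E$ is entire and $f$ is holomorphic in $\Sigma$. From
$M(P',P)=\Phi(P')\Phi(P)^{-1}$ we get, for any points $P_0,\dots,P_l$,
\begin{equation}\label{tel}
\frac{r(P_l)-r(P_0)}{A^2}=\sum_{j<l}
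\frac{M_{21}(P_{j+1},P_j)\,e^{-i\theta(P_j)-i\theta(P_{j+1})}}
{a(P_j)\,a(P_{j+1})}\,.
\end{equation}
If $P_0=O$ and $P_l=P$, the sum equals $E(P)/a(O)a(P)$. By analytic
continuation this last identity holds for all $y>0$. In $\Sigma\cap\{y>0\}$ it
gives
\begin{equation}\label{fE}
f(P)=\frac{a(P)\,r(P)}A=\frac{\chi_{21}(O)\,a(P)+A\,E(P)}{a(O)}\,.
\end{equation}
The denominators in (\ref{tel}) may have zeros which move with $j$. The next
lemma shows that they do little harm.

\begin{lem}\label{growth}
Let $v\ge0$, and let $K$ be a compact subset of $\{y\ge0\}$ on which
$v+4\xi\ne0$. For $P=(t,vt)$ with $t\ge1$, and for $k\in K$ with $y>0$,
\[
\log|E(P,k)|\le Cy^{-5}+2\max\big(0,\im\theta(P,k)\big)\,.
\]
If $K\subset\Sigma$, the same bound holds for $f$.
\end{lem}
\prf Let $l=\lceil t\rceil$, $P_j=jP/l$ and $g_j=g_{P_j}$. Note that
$\im\theta=y(x+4\xi t)$. Let $\Delta$ be the disc of centre $k$ whose radius is
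a small fixed multiple of $y$, so that $v+4\xi$ stays away from zero on
$\Delta$. Suppose first that $v+4\xi<0$. By (\ref{tel}) there is $c'>0$ such
that, on $\Delta$,
\[
|E|\le C\sum_je^{-3c'yj+g_j+g_{j+1}}\le\frac Cy\,e^{2G}\,,\qquad
G=\max_j\,(g_j-c'yj)\le g_0+\sum_{j\ge1}\frac{g_j^3}{(c'yj)^2}\,.
\]
By lemma \ref{jl}(iv) the mean of $G$ on $\Delta$ is at most $Cy^{-5}$. Since
$\log|E|$ is subharmonic, the bound follows. If $v+4\xi>0$, apply the same
argument to $Ee^{2i\theta(P)}$, numbering the points from $P$ to $O$. For $f$,
use (\ref{fE}) and take the mean over $\Delta$ once more to remove $a(O)$.
\finprf

\subsection{Absence of radiation}

\begin{prop}\label{rat}
Under the hypotheses of theorem \ref{H}, $\chi(P,\cdot)$ is a rational function
with $\chi(P,\infty)=I$. It has a denominator independent of $P$ and without
zeros in $\Sigma$. If $\chi^{(1)}$ has a pole at $\kappa\in D_2$, then
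\begin{equation}\label{out}
\liminf_{t\to+\infty}\|u(t)\|^2_{L^2(\RR_+)}\ge4\im\kappa\,.
\end{equation}
\end{prop}
\prf Choose $0<v_1<v_2$ and $t_n\to+\infty$ such that
$\int_{v_1t_n}^{v_2t_n}|u(t_n)|^2\to0$. Fix $v\in(v_1,v_2)$ and put
$P_n=(t_n,v_1t_n)$, $P_n'=(t_n,vt_n)$. Let $I_0$ be a short compact interval in
$(-v/4,-v_1/4)$.

\smallskip\noindent{\it Step 1: $f(P_n)\to0$ in $L^2(I_0)$.}
In a small rectangle around $I_0$ we have
$\log|\chi_{21}(P_n',k)|\le C|y|^{-5}$. For $y>0$ this is lemma \ref{growth}.
For $y<0$, equations (\ref{sym}) and (\ref{Adef}) give
$|\chi_{21}(k)|=|b(\bar k)/A(\bar k)|$, and we apply lemma \ref{jl}(iv) to $A$.
Levinson's log-log theorem \cite[Ch.~VII]{Koo} states that holomorphic functions
in a rectangle which are bounded by a decreasing function $F(|y|)\ge e$ with
$\int_0\log\log F<\infty$ form a normal family. It applies to
$\chi_{21}(P_n')$. For $y>0$ we have
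\[
|b(P_n',k)|\le\int_0^\infty e^{-2ys}|u(t_n,vt_n+s)|\,ds\to0\,.
\]
Every limit function therefore vanishes below the real axis, and so
$\chi_{21}(P_n')\to0$ uniformly on $I_0$. Now
$\Phi(P_n)=M(P_n,P_n')\Phi(P_n')$, and these matrices are unitary on $I_0$.
Lemma \ref{jl}(ii) proves the claim.

\smallskip\noindent{\it Step 2: $r(t_n,0)\to0$ in measure on a disc in
$\Sigma\cap D_2$.}
Consider the triangle in the upper half-plane with base $I_0$ and base angles
$\pi/8$. It lies in $\Sigma$ if $I_0$ is short. On the base,
$\log|f(P_n)|$ is nonpositive and tends to $-\infty$ in measure. On the other
two sides it is at most $Cy^{-5}$ by lemma \ref{growth}. This bound is
integrable for harmonic measure, whose density on these sides is $O(y^7)$.
Hence $f(P_n)\to0$ inside the triangle.

Fix a closed disc in its interior. By (\ref{fE}) and lemma \ref{jl}(iv),
$r(P_n)\to0$ in measure on the disc. Apply (\ref{tel}) to the segment from
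$(t_n,0)$ to $P_n$. There are $O(t_n)$ terms, each bounded by
$C\exp(-c't_n+2\max_jg_j)$, and $\max_jg_j$ is $O(t_n^{1/3})$ in $L^3$. The sum
thus tends to zero in measure, which proves the claim.

\smallskip\noindent{\it Step 3: continuation to $D_2$.}
Write $a_t=a(t,0,\cdot)$, and let $(E_t,E_t')$ be the second row of
$e^{-2ik^2t}M((t,0),O)$. Then $E_t\,b(O)+E_t'\,a(O)=a_t$. By lemma \ref{growth}
with $v=0$, the family $E_t$, $t\ge1$, is locally bounded in $D_2$. By the
maximum principle, so is $E_t'$. Every sequence $t\to+\infty$ thus has a
subsequence along which $E_t,E_t',a_t$ have holomorphic limits
$E_\infty,E_\infty',a_\infty$. By lemma \ref{jl}(iii), $a_\infty\not\equiv0$.

The ratio $E_\infty/a_\infty$ does not depend on the subsequence. Indeed, lemma
\ref{jl}(iv) and the Borel--Cantelli lemma give $g_{(j,0)}=o(j)$ almost
everywhere, so by (\ref{tel}) $E_t/a_t$ converges locally in measure on $D_2$.
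By (\ref{fE}) and step 2, $\chi_{21}(O)=-AE_\infty/a_\infty$ on a disc, and
hence on the connected set $\Sigma\cap D_2$. Using $\det\chi=1$ we obtain
\begin{equation}\label{cont}
\Phi^{(1)}(O)=\frac A{a_\infty}
\begin{pmatrix}E_\infty'\\-E_\infty\end{pmatrix}.
\end{equation}
This continues $\Phi^{(1)}$ meromorphically to $D_2$. A pole $\kappa\in D_2$ is
a zero of every limit $a_\infty$. Hurwitz's theorem and lemma \ref{jl}(i) then
give (\ref{out}).

\smallskip\noindent{\it Step 4: behaviour at infinity.}
By (\ref{sym}), $\chi$ is now meromorphic in $\CC$. Its poles and their orders
do not depend on $P$, because $M$ is entire and invertible. Let $|k|$ be large,
$y>0$ and $|\im k^2|\ge d$. By lemma \ref{jl}(iii), $\chi$ has no pole there and
$\chi^{(2)}=e_2+o(1)$ uniformly in $P$. For almost every $x\in(0,1)$,
\[
\partial_tr=(-2k\bar u+i\bar u_x)\,e^{-2i\theta}\chi_{22}^{-2}\,,\qquad
\int_\RR|u_x(s,x)|\,e^{-4d|s|}ds<\infty\,.
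\]
In $D_1$ we have $r\to0$ as $t\to-\infty$, by (\ref{chias}). In $D_2$ we have
$r\to0$ as $t\to+\infty$, by (\ref{tel}), (\ref{fE}) and (\ref{cont}).
Integrating from the appropriate end gives
\[
|\chi_{21}(t,x,k)|\le C\int_\RR\big(|k|+|u_x(s,x)|\big)e^{-4d|t-s|}ds=O(|k|)\,.
\]
With (\ref{sym}) this gives $\chi=O(|k|)$ for $|\im k^2|\ge d$. Outside a large
disc, the rest of the plane consists of four regions, each contained in a
sector of arbitrarily small angle. By (\ref{order}) and the
Phragm\'en--Lindel\"of principle the same bound holds in them. Hence $\chi$ is
rational. Its value at infinity is $I$, by $\chi^{(2)}=e_2+o(1)$ and
(\ref{sym}).

Finally, $\chi(t,x',k)=M\chi(t,x,k)e^{ik(x'-x)\sigma_3}$ is meromorphic for
every $x'>0$, and the argument just given applies to almost every $x'$. By
continuity the conclusion holds at every $P$.\finprf

\subsection{Proof of theorem \ref{H}}

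It remains to recover $u$ from $\chi$, which is a standard computation
(compare \cite{GKS}). Multiply $\chi$ by a fixed finite Blaschke product, equal
to $1$ at infinity, which cancels its poles in the upper half-plane. The result
$B(P,k)$ is rational, holomorphic for $y\ge0$, unitary for real $k$, and equal
to $I$ at infinity. Every such matrix function has a realization \cite{AG}
\[
B(O,k)=I-i\,\Gamma_0(k-\Lambda^\dagger)^{-1}\Gamma_0^\dagger\,,\qquad
\Lambda-\Lambda^\dagger=i\,\Gamma_0^\dagger\Gamma_0\,,
\]
with the spectrum of $\Lambda$ in $\{y>0\}$. Let $c_1,c_2$ be the rows of
$\Gamma_0$ and define $\Gamma$ by (\ref{GS}). The unique solution $S$ of
(\ref{GS}) is
$\int_0^\infty e^{-is\Lambda^\dagger}\Gamma^\dagger\Gamma e^{is\Lambda}ds$. It
is positive because $\Gamma_0$, and hence $\Gamma$, annihilates no eigenvector
of $\Lambda$.

We have $B(O,k)\Gamma_0(k-\Lambda)^{-1}=\Gamma_0(k-\Lambda^\dagger)^{-1}$ and
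$B(P)=M(P,O)B(O)e^{i\theta\sigma_3}$. Moreover
$(e^{i\theta\sigma_3}\Gamma-\Gamma_0)(k-\Lambda)^{-1}$ is entire. Hence
$B(P)\Gamma(k-\Lambda)^{-1}$ is holomorphic for $y\ge0$. By (\ref{GS}), the
matrix $W=I+i\Gamma(k-\Lambda)^{-1}S^{-1}\Gamma^\dagger$ is unitary for real $k$,
and
\[
\det W=\frac{\det(k-\Lambda^\dagger)}{\det(k-\Lambda)}=\frac1{\det B}\,.
\]
Thus $BW$ is holomorphic for $y\ge0$, unitary on the real axis, and has
determinant one. By reflection and Liouville's theorem, $BW=I$.

Write $B=I+B_1/k+B_2/k^2+\cdots$, so that
$B_1=-i\Gamma S^{-1}\Gamma^\dagger$. The equation $B_x=-ik[\sigma_3,B]+QB$ gives
\[
Q=i[\sigma_3,B_1]\,,\qquad\partial_xB_1=-i[\sigma_3,B_2]+QB_1\,.
\]
The first relation is the formula for $u$. The diagonal part of the second
gives $|u|^2=\partial_x\,{\rm tr}(\sigma_3\Gamma S^{-1}\Gamma^\dagger)$.
Differentiating (\ref{GS}) yields $S_x=\Gamma^\dagger\sigma_3\Gamma$, and
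(\ref{multi}) follows. Finally $B$ has a fixed denominator and norm one on the
real axis. So $B_1$ and $B_2$ are bounded, and hence so are $u$ and $u_x$.
\finprf

\section{Scattering theory\label{s4}}

We return to the setting of section \ref{s2}. The objects of section \ref{s3}
are now defined on each half-line, and we add the index $\pm$ when it is
needed.

\subsection{Incoming states}

Let
$m(t)^2=\|u_0(t)\|^2+\|u_+(t)\|^2_{L^2(0,1)}+\|u_-(t)\|^2_{L^2(0,1)}$
be the mass near the impurity. We first show that (\ref{past}) holds
automatically.

\begin{lem}\label{decay}
If $u$ consists of incoming solitons, then $m(t)=O(e^{ct})$ as $t\to-\infty$
for some $c>0$. On each side, $A(k)=\prod_j(k-k_j)/(k-\bar k_j)$, where the
product runs over the solitons of that side. For a single soliton one may take
any $c<\gamma:=4\im k_1^2$.
\end{lem}
\prf Fix a side. The coefficient $a$ of one soliton is $(k-k_j)/(k-\bar k_j)$
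\cite{ZS}. For compactly supported potentials separated by a gap of length $L$,
the coefficients $a$ multiply up to $O(e^{-2yL})$. Since $a$ is Lipschitz in
$L^2$, it follows that $a(t,x,k)$ converges to the stated product as
$t\to-\infty$, for fixed $x$. In particular $a(t,1,\cdot)$ has simple zeros
$k_j(t)\to k_j$.

By (\ref{cell}), the transfer matrices over unit times along $x=1$ tend to
$e^{-2ik^2\sigma_3}$. Since $\im k_j^2>0$, there is $t_*$ such that, before the
time $t_*$ and for $k$ near $k_j$, they preserve the cone
$\{|z_2|\le|z_1|\}\subset\CC^2$ and do not decrease $|z_1|$ in it. Let
$t\le t_*-1$ and $k=k_j(t-l)$, with $l$ a large integer. At time $t-l$ the
vector $\psi$ lies in the cone, since its second component vanishes. So
$|\psi|$ at time $t$ is at most $\sqrt2$ times its value at a time in
$[t_*-1,t_*]$, which is bounded. Letting $l\to\infty$ gives
$|a(t,1,k_j)|\le Ce^{2t\im k_j^2}$.

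Thus $k_j(t)\to k_j$ exponentially fast. The total mass is $4\sum y_j$, summed
over both sides. By lemma \ref{jl}(i),
\begin{equation}\label{mb}
m(t)^2\le4\sum|k_j(t)-k_j|\le C\sum|a(t,1,k_j)|\,,
\end{equation}
which proves the exponential decay.

Suppose now that there is one soliton and that $m=O(e^{ct})$. By (\ref{chias}),
$\det(\Phi^{(1)},\psi)=A$ in $D_1$. At $k_1$ the vector $\psi$ is therefore a
multiple of $\Phi^{(1)}$, and
$|a(t,1,k_1)|=C|e^{-2i\theta}\chi_{21}|=O(e^{(\gamma+c)t})$. By (\ref{mb}) we
can replace $c$ by $(\gamma+c)/2$, and we iterate.\finprf

\subsection{One soliton}

Assume that there is one incoming soliton, with parameter $k_1$. Choose
$\varphi\in C_0^\infty(0,1)$ with integral one. On each side put
\begin{equation}\label{Jdef}
J_t(k)=\int_{-\infty}^tds\int_0^1(4k\varphi-i\varphi')\,u\,e^{2i\theta}dx\,,
\qquad J=J_0\,.
\end{equation}
By lemma \ref{decay}, this is holomorphic for $4\im k^2<\gamma$. The function
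$J$ is linear in $u$, and yet it detects the poles of $\chi$.

\begin{lem}\label{pole}
Fix a side. Let $\kappa=k_1$, or let $\kappa=-k_1$ and assume that this side
does not radiate. Then $J$ continues meromorphically to a neighbourhood of
$\kappa$. It has a pole at $\kappa$ if and only if $\chi^{(2)}$ does.
\end{lem}
\prf For $k\in\Sigma$, the $t$-equation and (\ref{chias}) give
\begin{equation}\label{Jid}
\int\varphi\,\chi_{12}e^{2i\theta}dx=J_t+\int_{-\infty}^tds\int\varphi\,
e^{2i\theta}\big[(2ku+iu_x)(\chi_{22}-1)+i|u|^2\chi_{12}\big]dx\,.
\end{equation}
In the quadrant containing $\kappa$, the vector $\chi^{(2)}-e_2$ decays
exponentially as $s\to-\infty$, uniformly on compact sets which avoid the
poles. In $D_1$ this follows from (\ref{chias}) and the two-constants theorem,
applied to the bounded functions $b$ and $a-A$. In $D_3$ it follows from
(\ref{chias}) and proposition \ref{rat}. By the maximum principle the decay is
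also uniform near $\kappa$, after multiplication by a fixed power of
$k-\kappa$.

Integrate the term with $u_x$ by parts, using
$\partial_x\chi_{22}=-\bar u\chi_{12}$. The inner integral on the right of
(\ref{Jid}) is then $O(m(s)e^{\eps s-4s\im k^2})$ for some $\eps>0$. Hence the
last term is meromorphic on the part of the quadrant where $4\im k^2<\gamma$,
and also near $\kappa$. It tends to zero on a small circle around $\kappa$ as
$t\to-\infty$. So (\ref{Jid}) continues $J$. Since $J_t-J$ is entire, the
principal part of $J$ at $\kappa$ is the limit of that of the left-hand side.

Near $\kappa$ the solution $\Phi^{(1)}$ is holomorphic and nonzero. Choose a
holomorphic solution $\Xi$ of the Lax pair with $\det(\Phi^{(1)},\Xi)=1$. Then
$\Phi^{(2)}=\Xi+h(k)\Phi^{(1)}$, where $h$ is meromorphic and independent of
$P$. Thus $\chi_{12}e^{2i\theta}=e^{i\theta}\Xi_1+h\chi_{11}$, and
$\chi_{11}\to1$. The principal part of $J$ is therefore that of $h$.\finprf

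\noindent\underline{Proof of theorem \ref{A}:}
Let $k\in D_1$ with $4\im k^2<\gamma$. The transform
$\hat u=\int_{-\infty}^0e^{4ik^2t}u\,dt$ converges in
$\ck\oplus L^2(0,1)\oplus L^2(0,1)$. By (\ref{bb}), in this region
\[
(H-4k^2)\hat u=F\,,\qquad F=iu(0)-\int_{-\infty}^0e^{4ik^2t}N\,dt\,.
\]
Extend $F$ by zero for $x>1$. The $H^1$ bound shows that the norm of $N$ in the
region is $O(m^{1+\mu}+m^2)$. By lemma \ref{decay}, $F$ is holomorphic near
$k_1$ as well, and so is $(H-4k^2)^{-1}F$. The difference
$\hat u-(H-4k^2)^{-1}F$ solves the homogeneous equation, so it has the form
(\ref{stat}) with $\beta={\bf S}\alpha$. Since
$\int(4k\varphi-i\varphi')e^{4ikx}dx=0$, it contributes $4k\alpha_\pm$ to
$J^\pm(k)$ and $-4k\beta_\pm$ to $J^\pm(-k)$. Consequently
\begin{equation}\label{JS}
\begin{pmatrix}J^+(-k)\\J^-(-k)\end{pmatrix}+{\bf S}(k)
\begin{pmatrix}J^+(k)\\J^-(k)\end{pmatrix}
\quad\text{is holomorphic near }k_1\,.
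\end{equation}

We have $A^+(k_1)=0$ and $A^-=1$, and $\psi$ never vanishes. By (\ref{Adef})
and lemma \ref{pole}, $J^+$ has a pole at $k_1$ and $J^-$ has none. As
$R(k_1)T(k_1)\ne0$, (\ref{JS}) shows that both $J^+$ and $J^-$ have a pole at
$-k_1$.

Suppose that one side does not radiate. On that side $\chi^{(2)}$ has a pole at
$-k_1$, by lemma \ref{pole}. By (\ref{sym}), $\chi^{(1)}$ has a pole at
$-\bar k_1\in D_2$. By (\ref{out}), this side eventually carries the whole mass
$4y_1$. The mass on the other side then tends to zero, so that side does not
radiate either. The same argument shows that it too carries the mass $4y_1$,
which is a contradiction.\finprf

\subsection{Many solitons on the $\delta$-impurity}

When several solitons come in, counting mass is no longer enough, and we use
complex time. The entries of $\Gamma$, $\Gamma^\dagger$ and $S$ in (\ref{GS})
are finite sums of polynomials times exponentials in $(t,x)$. Hence
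$\tau=\det S$ is entire of exponential type and positive for real $(t,x)$. The
functions $u$ and $\bar u$ extend to meromorphic functions $u$ and $\wt u$ on
$\CC^2$, with $\tau u$ and $\tau\wt u$ entire of exponential type. In general a
tilde will denote the meromorphic extension of the complex conjugate.

If $u_\pm$ are both of this form and satisfy (\ref{delta}), we define $q$ and
$s$ by
\begin{equation}\label{qs}
u_\pm(t,0)=q(t)\,,\qquad\partial_xu_\pm(t,0)=\eta\,q(t)\pm s(t)\,.
\end{equation}
The following lemma is proved in appendix \ref{app}.

\begin{lem}\label{entire}
If $\eta\ne0$, the function $\wt q\,s$ is entire.
\end{lem}

\noindent\underline{Proof of theorem \ref{B}:}
By lemma \ref{decay} and theorem \ref{H}, both $u_\pm$ have the form
(\ref{multi}). They are smooth up to $x=0$, so (\ref{delta}) holds pointwise.
By lemma \ref{entire}, $\wt qs$ is an entire quotient of functions of
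exponential type. By Lindel\"of's theorem it is itself of exponential type. It
is bounded on the real axis. It decays exponentially as $t\to-\infty$, because
$s$ is bounded and $|q|^2\le Cm$ by the $H^1$ bound.

A nonzero entire function $F$ of exponential type which is bounded on $\RR$
satisfies $\int\log|F|\,(1+t^2)^{-1}dt>-\infty$ \cite[Ch.~III]{Koo}. Hence
$\wt qs\equiv0$. If $s\equiv0$, then $u_+$ and $u_-$ have the same Cauchy data
at $x=0$. If $q\equiv0$, the same is true of $u_+$ and $-u_-$. These data
determine all $x$-derivatives through (\ref{nls}), and both functions are real
analytic. The theorem follows.\finprf

\section{Discussion and conclusions\label{s5}}

We have shown that, for the classical focusing NLS equation with a local bulk
interaction, reflection and transmission cannot be combined with elastic
soliton scattering. No choice of the shape of the impurity, of its internal
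states or of its nonlinearity within definition \ref{imp} changes this, since
only its linear amplitudes enter theorem \ref{A}. The result does not conflict
with factorized scattering in models where mirror points interact
\cite{MRS,CC}, because our argument needs each half-line to obey (\ref{nls}) on
its own.

The proof of theorem \ref{A} does not use that there are two half-lines. For a
junction of finitely many half-lines, suppose that the column of
${\bf S}(k_1)$ which corresponds to the incoming soliton has at least two
nonzero entries. Then every half-line with a nonzero entry radiates. At a
Kirchhoff vertex with $n\ge3$ edges the entries are $2/n-1$ and $2/n$, so every
soliton radiates into every edge.

Several questions remain open. We have no quantitative lower bound on the
radiated mass, and we do not decide whether the rest of the soliton is
transmitted, reflected or captured. For a general potential we have not
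excluded elastic scattering at the isolated zeros of $R$. Finally, the
exponential decay (\ref{past}) is essential to our argument. A version of
theorem \ref{B} for solutions which stay trapped at all times would be a main
step towards soliton resolution for the NLS equation with a $\delta$-impurity.

\appendix
\section{Proof of lemma \ref{entire}\label{app}}

Fix a complex time, which we translate to $t=0$, and work near $(t,x)=(0,0)$.
Consider first one side, and put $\rho=u\wt u$. By analytic continuation,
\begin{equation}\label{cx}
iu_t+u_{xx}+2\rho u=0\,,\qquad-i\wt u_t+\wt u_{xx}+2\rho\wt u=0\,,\qquad
\rho=\partial_x^2\log\tau\,.
\end{equation}
We have $\tau(t,0)\not\equiv0$. Dividing $\tau$ by a power of $t$, we may also
assume $\tau(0,x)\not\equiv0$. The functions $u$ and $\wt u$ have no pole along
$t=0$, since the time derivative in (\ref{cx}) would be more singular than the
other terms. They are therefore holomorphic where $\tau\ne0$.

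Give $x$ weight $1$ and $t$ weight $2$. The part of lowest weight of $\tau$ is
a constant multiple of
\[
\tau^0=x^\nu\,t^{\nu'}\prod_j(x^2-\lambda_jt)\,,\qquad\lambda_j\ne0\,.
\]
We examine the possible values of $\nu$.

\smallskip\noindent{\it The case $\nu=0$.}
The weight of $\tau^0$ is an even number $2l$, and $\tau(t,0)$ vanishes exactly
to order $l$. The derivative $\partial_x^j\tau(t,0)$ vanishes at least to order
$l-\lfloor j/2\rfloor$. Hence
\begin{equation}\label{even}
\partial_x^j\log\tau\,(t,0)=O(t^{-\lfloor j/2\rfloor})\,,\qquad j\ge1\,.
\end{equation}

\smallskip\noindent{\it The case $\nu\ge1$.}
The parts of lowest weight of $u$ and $\wt u$ are rational functions
$u^0,\wt u^0$ which satisfy (\ref{cx}) with $\tau^0$ in place of $\tau$. Let
$p,\wt p$ be their pole orders along $x=0$. As $u^0\wt u^0\sim-\nu/x^2$, we get
$p+\wt p=2$ and $p(p+1)=\wt p(\wt p+1)=2\nu$. Thus $p=\wt p=\nu=1$. By
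homogeneity,
\[
u^0=\alpha\,(x^{-1}+hx+\cdots)\,,\qquad
\wt u^0=-\alpha^{-1}(x^{-1}+\wt hx+\cdots)\,,
\]
where $\alpha$ is a constant multiple of $t^n$ for some integer $n$, and
$h,\wt h$ depend on $t$. Then $u^0\wt u^0=-x^{-2}+w+O(x^2)$ with $w=-h-\wt h$.
At order $x^{-1}$ the two equations read $in/t+2(w-h)=0$ and
$in/t+2(w-\wt h)=0$. Their sum gives $w=-in/3t$.

Fix a small $\eps>0$. By Rouch\'e's theorem, for small $t\ne0$ the function
$\tau(t,\cdot)$ has exactly one zero $z(t)$ in the disc
$|x|\le\eps|t|^{1/2}$. The function $z$ is holomorphic, with $z=O(t)$ and
$z\not\equiv0$. The quotient $\tau/(x-z)$ is holomorphic, and its part of lowest
weight is proportional to $\tau^0/x$. So (\ref{even}) applies to it, and at
$x=0$
\begin{equation}\label{odd}
\rho=-\frac1{z^2}-\frac{in}{3t}+O(1)\,,\qquad
\rho_x=-\frac2{z^3}+O(t^{-1})\,.
\end{equation}
The integer $n$ is determined by the boundary value $q$. Indeed, by (\ref{cx})
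the pole of $u$ along $x=z(t)$ is at most simple, so $(x-z)u$ is holomorphic in
the disc. On the boundary of the disc it equals $xu^0(1+o(1))$. Cauchy's formula
gives $-zq=\alpha(1+o(1))$, and likewise $z\wt q=\alpha^{-1}(1+o(1))$. Thus
$q/\wt q$ has order $2n$ at $t=0$.

\smallskip\noindent{\it The impurity excludes the second case.}
At $x=0$, (\ref{qs}) gives
\begin{equation}\label{rr}
\rho^+=\rho^-\,,\qquad\rho^+_x+\rho^-_x=4\eta\,\rho^+\,,\qquad
\rho^+_x-\rho^-_x=2(\wt qs+q\wt s)\,.
\end{equation}
The function $\rho(t,0)$ has at most a simple pole in the first case, and a
pole of order at least two in the second. So both sides are in the same case.
Suppose that it is the second. The integer $n$ is the same on both sides, so
(\ref{odd}) gives $z_-^{-2}=z_+^{-2}+O(1)$, and therefore
$z_-^{-3}=\pm z_+^{-3}+O(z_+^{-1})$. Since $t^{-1}=O(z_+^{-1})$, the middle
equation in (\ref{rr}) becomes
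\[
-2(1\pm1)\,z_+^{-3}=-4\eta\,z_+^{-2}+O(z_+^{-1})\,.
\]
For $\eta\ne0$ this is impossible with either sign. Hence (\ref{even}) holds on
both sides.

\smallskip\noindent{\it Conclusion.}
The local conservation laws of mass and momentum are $\rho_t=j_x$ and
$j_t=\Pi_x$, where
\[
j=i(\wt uu_x-u\wt u_x)\,,\qquad
\Pi=2u_x\wt u_x+2\rho^2+i(\wt uu_t-u\wt u_t)\,.
\]
Integrating them in $x$ gives
\[
j=\partial_t\partial_x\log\tau+h_1(t)\,,\qquad
\Pi=\partial_t^2\log\tau+xh_1'(t)+h_2(t)\,.
\]
The functions $h_1,h_2$ are holomorphic at $t=0$, as one sees by choosing $x$
with $\tau(0,x)\ne0$. Now set $x=0$. By (\ref{even}), $\partial_x\log\tau$ is
holomorphic, and hence so is $j^+=i(\wt qs-q\wt s)$. Next, $\Pi^\pm$ have no
residue at $t=0$, because $\partial_t\log\tau^\pm$ are meromorphic. By
(\ref{qs}),
\[
\Pi^+-\Pi^-=4\eta\,(\wt qs+q\wt s)\,.
\]
By (\ref{rr}) and (\ref{even}) the right-hand side has at most a simple pole,
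so it is holomorphic. Both $\wt qs\pm q\wt s$ are thus holomorphic at the chosen
time, which was arbitrary.\finprf

\end{document}
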